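\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\BV}{BV_{\mathbb{Z}}}
\newcommand{\Om}{\Omega}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\ep}{\epsilon}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\vol}{\operatorname{Vol}}

\begin{document}

\title[Rellich's conjecture for CMC hypersurfaces]{Rellich's conjecture for constant mean curvature hypersurfaces}
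\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Rellich's conjecture in every dimension. Let $\Ga$ be a closed, connected, oriented submanifold of codimension two in a ball of radius $R$ in $\R^{n+1}$. For every $0<c<n/R$, we show that $\Ga$ bounds a large hypersurface of constant mean curvature $c$, in addition to the classical small one. The range of $c$ is sharp. Moreover, the large solution has multiplicity one and is smoothly embedded up to the boundary, apart from an interior singular set of codimension at least seven.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $\Ga^{n-1}\subset\R^{n+1}$ be a closed oriented submanifold. The Plateau problem for constant mean curvature (CMC) asks for a compact oriented hypersurface with boundary $\Ga$ whose mean curvature, the sum of the principal curvatures, equals a given number $c$. Its solutions are the critical points of
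\begin{equation}
\A^c=\operatorname{Area}-c\vol
\end{equation}
with fixed boundary. If $\Ga$ is a round sphere of radius $R$ and $0<c<n/R$, there are two evident solutions: a small spherical cap and a large one. Rellich conjectured that every closed curve in $\R^3$ likewise bounds two solutions for all small $c>0$. This was proved in the 1980s by Brezis-Coron \cite{BC84} and by Struwe and Steffen \cite{St85,Ste86}. Their proofs rest on conformal parametrization. They give branched immersed disks, and they do not apply to hypersurfaces of higher dimension.

In this article we use a min-max argument to produce the second solution in \emph{all} dimensions, as an \emph{embedded} hypersurface, for the full range of $c$ suggested by the spherical caps.

\begin{theorem}\label{T:A}
Let $n\geq2$, and let $\Ga\subset\overline B_R\subset\R^{n+1}$ be a smooth, closed, connected, oriented, embedded submanifold of dimension $n-1$. For every $0<c<n/R$ there exist two compact, connected, oriented hypersurfaces $\Si_0,\Si_1$ with boundary $\Ga$ and constant mean curvature $c$, such that
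\[
\Si_0\subset\overline B_R\qquad\text{and}\qquad\Si_1\not\subset\overline B_{n/c}.
\]
Both are smooth and embedded up to the boundary, outside a compact set disjoint from $\Ga$. This set is empty if $n\leq6$, and has Hausdorff dimension at most $n-7$ otherwise. If $n\leq6$, then $\Si_0\cap\Si_1=\Ga$ and $\Si_1$ has Morse index one.
\end{theorem}

Here both hypersurfaces induce the given orientation on $\Ga$, and the mean curvature is taken with respect to the corresponding normal. Reversing the orientation therefore covers $-n/R<c<0$. The index is that of the Jacobi operator with Dirichlet boundary condition. The small solution $\Si_0$ is classical, and the content of the theorem is the existence of $\Si_1$. Theorem \ref{T:main} below also treats disconnected boundaries, and shows that $\Si_1$ has the least value of $\A^c$ among embedded solutions that leave $\overline B_{n/c}$.

\begin{remark}
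The bound on $c$ is optimal. Let $\Ga$ be a round sphere of radius $R$ in a hyperplane with unit normal $e$. The conormal $\eta$ of any compact solution satisfies the flux identity $|\int_\Ga\eta\cdot e|=\frac{cR}{n}\mH^{n-1}(\Ga)$. Hence there is no solution for $c>n/R$, as observed by Heinz \cite{He69}. For $c=n/R$ the identity forces $\eta=\pm e$, and by unique continuation the only connected solution is a hemisphere.
\end{remark}

For $n=2$ the problem has a long history. Small solutions were constructed by Heinz \cite{He54} and, for all $c\leq2/R$, by Hildebrandt \cite{Hi70}. Brezis-Coron \cite{BC84} found a second disk for all $0<c<2/R$, and Struwe \cite{St86} later showed that a strict relative minimizer is always accompanied by a second disk. These results prescribe the topology but allow self-intersections. Theorem \ref{T:A} gives embeddedness but does not prescribe the topology, as one must expect when $\Ga$ is knotted. We do not address the analog of Struwe's criterion beyond the range $c<n/R$.

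In higher dimensions, small solutions were obtained as integral currents by Duzaar-Fuchs \cite{DF91} and Duzaar \cite{Du93}. Their boundary regularity is due to Duzaar-Steffen \cite{DS93}, who extended the work of Hardt-Simon \cite{HS79}. Large CMC hypersurfaces with a given boundary have been found by prescribing the volume \cite{DS92} or the area \cite{Du96}. In those problems the mean curvature is a Lagrange multiplier, so one cannot choose its value. We also mention that Mou-Yang \cite{MY96} found multiple solutions of the higher dimensional $H$-system. Such maps need not be conformal, and so need not parametrize CMC hypersurfaces. To our knowledge, for $n\geq3$ the conjecture was open even for small $c$, and the embeddedness in Theorem \ref{T:A} is new also for $n=2$.

\medskip
Our starting point is the min-max theory of Zhou-Zhu \cite{ZZ19}, which produces closed, almost embedded hypersurfaces of any prescribed constant mean curvature in closed manifolds of dimension three to seven. Their idea is to look for a mountain pass of $\A^c$ among sets of finite perimeter, and to exploit that volume is of higher order than area at small scales. Through the isoperimetric inequality this creates the pass, and it also makes the volume term negligible in the regularity theory. We use it for both purposes.

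Mazurowski \cite{Ma25} adapted this theory to closed hypersurfaces in $\R^{n+1}$, assuming that the min-max value lies below that of a sphere at infinity. For fixed boundaries and $c=0$, min-max theories were developed by De Lellis-Ramic \cite{DR18} and Montezuma \cite{Mo20}. They require $\Ga$ to lie on the boundary of a strictly convex domain that confines all the hypersurfaces, and this is essential for their boundary regularity. No such domain is available for a large solution.

\subsection{Min-max procedure}

We sketch the argument after scaling so that $c=n$ and $R<1$. Fix $R<\rho<1$ and let $B=B_\rho$. We consider hypersurfaces $\Si_0+\partial\Om$, where $\Om$ is a set of finite perimeter and the sum is taken as currents, and we put
\[
E(\Om)=\A^c(\Si_0+\partial\Om)-\A^c(\Si_0).
\]
A sweepout is a path of sets which starts almost inside $B$ and ends where $E<0$. The min-max value $\bL$ is the infimum over sweepouts of the supremum of $E$.

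The main new ingredient is a group of radial maps $\Phi_t$, $t>0$. They fix $B$ pointwise, and are given outside $B$ by
\begin{equation}\label{E:flow}
|\Phi_t(x)|^{n/2}-\rho^{n/2}=\sqrt t\,\big(|x|^{n/2}-\rho^{n/2}\big).
\end{equation}
We show that
\[
t\longmapsto E(\Phi_t\Om)\quad\text{is concave for every set }\Om .
\]
This is where the sharp condition $R<1$ enters. It has the following consequences.
\begin{itemize}
\item The value $\bL$ can be computed using only the orbits of $\Phi_t$. The min-max problem thus becomes a minimization problem, in the spirit of Nehari \cite{Ne60}.
\item A change inside $B$ shifts the energy of a whole orbit by a constant. A solution therefore \emph{minimizes} $\A^c$ in $B$, and its boundary regularity follows from the theory for minimizers.
\item A unit sphere crossing $\Si_0$ cannot give a solution, so $\bL$ is smaller than the energy of a sphere. As in \cite{BC84,Ma25}, this strict inequality prevents a loss of compactness.
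\item A change in a small ball of radius $r$ elsewhere moves the maximum point of the orbit by $O(r^n)$, at a cost of only $O(r^{2n})$. This is no larger than the volume term, so a solution is almost area minimizing.
\end{itemize}
The last point is related to the observation of Chodosh-Liokumovich-Spolaor \cite{CLS22} that unstable minimal hypersurfaces obtained by one-parameter min-max have strong local minimizing properties. In our setting the unstable direction is known in advance. We therefore need neither the combinatorial argument of Almgren-Pitts nor curvature estimates for stable hypersurfaces.

\subsection{Outline of the paper}

Section 1 fixes the notation. Section 2 states the regularity theorems that we quote and constructs the small solution. In Section 3 we prove the concavity, set up the min-max problem and state the main theorem in full. In Section 4 we reduce to radial sweepouts and show that an optimal one exists. In Section 5 we show that its maximal slice is stationary and almost minimizing. Section 6 establishes regularity, rules out closed components, and completes the proof of Theorem \ref{T:A}.

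\section{Notation}

Our references for currents and $BV$ functions are \cite{Si83} and \cite{AFP00}. Throughout, $n\geq2$, and $\Ga\subset\overline B_R$ is a nonempty, smooth, closed, oriented, embedded $(n-1)$-dimensional submanifold of $\R^{n+1}$, not necessarily connected. After scaling, we always assume that
\[
c=n\qquad\text{and}\qquad R<1 .
\]
We use the following notation.
\begin{itemize}
\item[a)] $B_r(p)$ is an open ball, $B_r=B_r(0)$, and $|\Om|$ is Lebesgue measure. We set $\omega=|B_1|$, so that the unit sphere has area $(n+1)\omega$.
\item[b)] An integer rectifiable $n$-current $T$ has mass $\M(T)$, weight measure $\|T\|$ and orienting unit normal $\nu$. The current of an oriented submanifold $N$ is $[[N]]$. The unit sphere with its outward normal has mean curvature $n$.
\item[c)] $\BV$ is the space of integer valued functions in $BV(\R^{n+1})$. For $u\in\BV$, we write $\partial u$ for the boundary of the $(n+1)$-current defined by $u$, so $\|\partial u\|=|Du|$.
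\item[d)] $\C\subset\BV$ is the space of sets of finite volume and perimeter, identified with their characteristic functions and given the $L^1$ topology. We write $P(\Om;U)$ for the perimeter in $U$ and $\partial^*\Om$ for the reduced boundary. The current $\partial\Om$ carries the outward normal.
\item[e)] For a unit normal $\nu$ at $x\neq0$, we put $s=\nu\cdot x/|x|\in[-1,1]$.
\end{itemize}
An integral $n$-cycle supported in a closed ball equals $\partial u$ for a unique $u\in\BV$, and $u$ vanishes outside that ball. The sharp Sobolev inequality and $|u|\leq|u|^{(n+1)/n}$ give the isoperimetric inequality
\begin{equation}\label{E:iso}
\M(\partial u)\geq(n+1)\,\omega^{\frac1{n+1}}\Big(\int|u|\Big)^{\frac n{n+1}},\qquad u\in\BV .
\end{equation}

For $T$ with compact support, we define
\[
\A(T)=\M(T)-n\vol(T),\qquad\vol(T)=\frac1{n+1}\int x\cdot\nu\,d\|T\| .
\]
The functional $\vol$ is linear, and $\vol(\partial u)=\int u$. In particular $\A$ takes the value $\omega$ on every unit sphere. The first variation of $\A$ along a compactly supported Lipschitz vector field $Y$ is
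\[
\delta\A_T(Y)=\int\big(\Div_TY-n\,Y\cdot\nu\big)\,d\|T\| .
\]
We call $T$ \emph{stationary in} an open set $U$ if this vanishes for all smooth $Y$ with compact support in $U$. On a smooth hypersurface $\Si$ of mean curvature $n$, the second variation along $\varphi\nu$ is
\[
Q(\varphi)=\int_\Si|\nabla\varphi|^2-|A|^2\varphi^2 .
\]

\section{Preliminaries}

This section contains the two regularity theorems that we quote, a lemma on components of CMC currents, and the construction of the small solution.

\subsection{Regularity of minimizers}

\begin{definition}\label{D:regular}
Let $T$ be an integral $n$-current with $\partial T=[[\Ga]]$. A point $p\in\spt T$ is \emph{regular} if, in some neighborhood of $p$, there are a connected, oriented, properly embedded smooth hypersurface $N$ and an integer $m\geq1$ such that either
\begin{itemize}
\item[(a)] $p\notin\Ga$ and $T=m[[N]]$; or
\item[(b)] $p\in\Ga$, the submanifold $\Ga$ divides $N$ into two halves $N^\pm$, and $T=m[[N^+]]+(m-1)[[N^-]]$.
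\end{itemize}
The remaining points of $\spt T$ form the closed \emph{singular set} $\mS$. We say that $T$ is \emph{regular in} an open set $U$ if $\mS\cap U$ is disjoint from $\Ga$, is empty for $n\leq6$, and has Hausdorff dimension at most $n-7$ for $n\geq7$. We call $T$ a \emph{CMC current} if it has compact support, is regular in $\R^{n+1}$, and is stationary in $\R^{n+1}\setminus\Ga$.
\end{definition}

\begin{theorem}[Duzaar \cite{Du93}, Duzaar-Steffen \cite{DS93}]\label{T:DS}
Let $T$ be a compactly supported integral $n$-current with $\partial T=[[\Ga]]$, and let $U$ be open. Suppose that
\begin{equation}\label{E:minimizing}
\M(T)\leq\M(T+\partial w)-n\int w
\end{equation}
for all $w\in\BV$ with compact support in $U$. Then $T$ is regular in $U$ and stationary in $U\setminus\Ga$.
\end{theorem}

Here we have combined the $C^{1,\gamma}$ regularity proved in those papers with Schauder theory. When (\ref{E:minimizing}) holds, we say that $T$ \emph{minimizes $\A$ in $U$}.

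\begin{theorem}[Tamanini \cite{Ta82,Ta84}]\label{T:Tam}
Let $\Om\in\C$ and let $U$ be open. Suppose that there are $C,r_0>0$ such that
\[
P(\Om;B_r(p))\leq P(\La;B_r(p))+Cr^{n+1}
\]
whenever $B_r(p)\subset U$, $r\leq r_0$, and $\La\in\C$ satisfies $\La\triangle\Om\subset\subset B_r(p)$. Then $\spt(\partial\Om)\cap U$ is an embedded $C^{1,\gamma}$ hypersurface for some $\gamma>0$, outside a relatively closed set which is empty for $n\leq6$ and has dimension at most $n-7$ for $n\geq7$.
\end{theorem}

\subsection{Parts of a CMC current}

An integer rectifiable current $Z$ is a \emph{part of $T$ in $U$} if $\|Z\|+\|T-Z\|=\|T\|$ as measures in $U$. Equivalently, $Z$ has the orientation of $T$ and no larger multiplicity there. A part of a part is again a part. By the coarea formula, $\partial\{u\geq k\}$ is a part of $\partial u$ for $u\in\BV$ and $k\geq1$. A \emph{closed part} of $T$ is a part in $\R^{n+1}$ with $\partial Z=0$.

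\begin{lemma}\label{L:parts}
Let $T$ be a CMC current with singular set $\mS$.
\begin{itemize}
\item[(i)] If $Z$ is a part of $T$ in $U$ and $\partial Z=0$ in $U\setminus\mS$, then $\partial Z=0$ in $U$, and $\delta\A_Z(Y)=0$ for every Lipschitz field $Y$ with compact support in $U$.
\item[(ii)] Every nonzero closed part $Z$ of $T$ satisfies $\A(Z)\geq\omega$.
\end{itemize}
\end{lemma}

\begin{proof}
Near a regular point in $U$, the Constancy Theorem shows that $Z$ is a nonnegative multiple of the hypersurface $N$ in Definition \ref{D:regular}. In case (b) with $m=1$ this multiple is zero, because $Z$ vanishes on $N^-$. In all other cases $N$ has mean curvature $n$. Thus $\delta\A_Z(Y)=0$ if $Y$ vanishes near $\mS$.

The set $\mS$ is compact and disjoint from $\Ga$, so the monotonicity formula gives $\|T\|(B_r(p))\leq Cr^n$ for $p\in\mS$ and small $r$. Since $\mH^{n-1}(\mS)=0$, we can cover $\mS$ by finitely many such balls with $\sum r_i^{n-1}$ arbitrarily small. This yields smooth functions $0\leq\zeta_k\leq1$ which vanish near $\mS$, tend to $1$ off $\mS$, and satisfy $\int|\nabla\zeta_k|\,d\|T\|\to0$. Multiplying test forms and vector fields by $\zeta_k$ proves (i).

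For (ii), write $Z=\partial w$ and $V=\int w$. Taking $Y=x$ near $\spt Z$ in (i) gives $\M(Z)=(n+1)V$. Hence $\A(Z)=V>0$, and (\ref{E:iso}) gives $V\geq\omega$.
\end{proof}

\subsection{The small solution}

For an integral $n$-current $S$ supported in $\overline B_R$ and $u\in\BV$, put
\[
E_S(u)=\M(S+\partial u)-\M(S)-n\int u .
\]
This functional is lower semicontinuous in $L^1$. We first compute the effect of cutting along a sphere.

\begin{lemma}\label{L:cut}
Let $\rho>R$. For $u\in\BV$ we have
\begin{equation}\label{E:cut1}
E_S(u)\geq E_S(u\chi_{B_\rho})+n\int_{|x|>\rho}\Big(\frac{|u|}{|x|}-u\Big)dx .
\end{equation}
For $\Om\in\C$ we have
\begin{equation}\label{E:cut2}
E_S(\Om)=E_S(\Om\cap B_\rho)+b+\int_{\partial^*\Om\setminus\overline B_\rho}(1-s)\,d\mH^n+n\int_{\Om\setminus B_\rho}\Big(\frac1{|x|}-1\Big)dx ,
\end{equation}
where $b\geq0$ depends only on the two traces of $\chi_\Om$ on the sphere $\{|x|=\rho\}$.
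\end{lemma}

\begin{proof}
Let $u^i,u^e$ be the interior and exterior traces. Since $\spt S\subset B_\rho$,
\[
E_S(u)-E_S(u\chi_{B_\rho})=\int_{|x|=\rho}\big(|u^i-u^e|-|u^i|\big)+|Du|(\{|x|>\rho\})-n\int_{|x|>\rho}u .
\]
We apply the divergence theorem to $|u|$ and the field $x/|x|$, whose divergence is $n/|x|$. With $s$ computed from the normal of $\partial|u|$, it gives
\[
\int_{|x|>\rho}s\;d\big|D|u|\big|=\int_{|x|=\rho}|u^e|+n\int_{|x|>\rho}\frac{|u|}{|x|} .
\]
Put $b=\int_{|x|=\rho}(|u^i-u^e|+|u^e|-|u^i|)\geq0$. Combining the two identities gives (\ref{E:cut2}) for $u=\chi_\Om$. It gives (\ref{E:cut1}) in general, because $\big|D|u|\big|\leq|Du|$ and $s\leq1$.
\end{proof}

The next result is known, see \cite{DF91,Du93,DS93}. We include the short proof.

\begin{proposition}\label{P:small}
Among integral currents with boundary $[[\Ga]]$ and support in $\overline B_1$, there is a minimizer $T_0$ of $\A$. It is a CMC current, and $\spt T_0\subset\overline B_R$.
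\end{proposition}

\begin{proof}
The class contains the cone $S$ over $\Ga$ with vertex $0$. On this class $\A\geq\M/(n+1)$, and $\vol$ is weakly continuous. So a minimizer exists by the Federer-Fleming compactness theorem. Write it as $T_0=S+\partial u$, with $u=0$ outside $\overline B_1$. By minimality and (\ref{E:cut1}), $u=0$ almost everywhere outside $B_\rho$ for every $\rho\in(R,1)$. Thus $\spt T_0\subset\overline B_R$, and Theorem \ref{T:DS} applies with $U=B_1$.
\end{proof}

From now on we fix $T_0$ and a radius $\rho\in(R,1)$, and we write
\[
E=E_{T_0},\qquad B=B_\rho,\qquad v(\Om)=|\Om\setminus B| .
\]
The following lemma allows us to work with sets in place of integer valued functions.

\begin{lemma}\label{L:levels}
Let $u\in\BV$.
\begin{itemize}
\item[(i)] If $u\leq0$ almost everywhere outside $B_1$, then $E(u)\geq0$.
\item[(ii)] In general, $E(u)\geq\sum_{k\geq1}E(\{u\geq k\})$.
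\end{itemize}
\end{lemma}

\begin{proof}
Under the hypothesis of (i), both terms on the right of (\ref{E:cut1}) are nonnegative.

For (ii), write $u=\sum_{k\geq0}u_k$, where $u_0=\min(u,0)$ and $u_k=\chi_{\{u\geq k\}}$ for $k\geq1$. Orient a countably rectifiable set which carries $T_0$ and $\partial u$. Let $m,j,j_k$ be the signed multiplicities of $T_0,\partial u,\partial u_k$ on it. Each $u_k$ is a nondecreasing function of $u$. So at almost every point the numbers $j_k$ have a common sign and add up to $j$. The function $h(z)=|m+z|-|m|$ is convex and vanishes at $0$. Hence $h(j_k)\leq(j_k/j)h(j)$ where $j\neq0$, and $\sum_kh(j_k)\leq h(j)$ almost everywhere. Since $\sum_k|h(j_k)|\leq|j|$, we may integrate to get $\sum_{k\geq0}E(u_k)\leq E(u)$. Finally, $E(u_0)\geq0$ by (i).
\end{proof}

\section{The min-max construction}

In this section we prove that $E$ is concave along the radial deformations (\ref{E:flow}). We then define sweepouts and state the main theorem.

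\subsection{Radial deformations}

For $|x|\geq\rho$ and $t>0$, let
\[
\theta=(\rho/|x|)^{n/2}\in(0,1],\qquad\alpha=\theta+\sqrt t\,(1-\theta),\qquad\Phi_t(x)=\alpha^{2/n}x .
\]
Let $\Phi_t(x)=x$ on $B$. This agrees with (\ref{E:flow}), which shows that $\Phi_t\circ\Phi_{t'}=\Phi_{tt'}$. Outside $\overline B$, the differential of $\Phi_t$ stretches the directions orthogonal to $x$ by $\alpha^{2/n}$ and the radial direction by $\sqrt t\,\alpha^{2/n-1}$. Since $\alpha$ lies between $1$ and $\sqrt t$, the maps $\Phi_t$ are bi-Lipschitz, locally uniformly in $t$. In particular $(t,\Om)\mapsto\Phi_t\Om$ is continuous in $\C$.

The Jacobian determinant of $\Phi_t$ outside $\overline B$ is $\sqrt t\,\alpha^{1+2/n}$. The cofactor matrix, which transforms $\nu\,d\mH^n$, multiplies the radial component of $\nu$ by $\alpha^2$ and the other components by $\sqrt t\,\alpha$. Also $\Phi_t$ changes neither $\Om\cap B$ nor the traces on $\{|x|=\rho\}$. Thus (\ref{E:cut2}) and the area formula give
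\begin{equation}\label{E:e}
e_\Om(t):=E(\Phi_t\Om)=a(\Om)+\int_{\partial^*\Om\setminus\overline B}f\,d\mH^n+n\int_{\Om\setminus B}g\,dx .
\end{equation}
Here $a(\Om)=E(\Om\cap B)+b\geq0$ is independent of $t$, and
\begin{equation}\label{E:fg}
f=\sqrt{s^2\alpha^4+(1-s^2)\,t\alpha^2}-s\alpha^2\geq0,\qquad g=\sqrt t\,\alpha\Big(\frac1{|x|}-\alpha^{2/n}\Big).
\end{equation}
On compact intervals of $t>0$, the functions $f,g$ and each of their $t$-derivatives are bounded uniformly in $x$ and $s$. So $e_\Om$ is smooth, and we may differentiate under the integral signs.

\begin{proposition}[Concavity]\label{P:concave}
There is $\kappa=\kappa(n,\rho)>0$ such that the following hold for every $\Om\in\C$.
\begin{itemize}
\item[(i)] $e_\Om$ is concave on $(0,\infty)$, and $e_\Om''\leq-2\kappa\,v(\Om)$ on $(0,4]$.
\item[(ii)] $\liminf_{t\to0}e_\Om(t)\geq0$. Consequently $e_\Om(t)\geq0$ whenever $e_\Om'(t)\geq0$.
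\item[(iii)] If $v(\Om)=0$, then $e_\Om$ is constant. If $v(\Om)>0$, then $e_\Om$ is strictly concave and tends to $-\infty$ as $t\to\infty$.
\end{itemize}
\end{proposition}

\begin{proof}
We show that both integrands in (\ref{E:e}) are concave in $t$. For fixed $s$, consider
\[
\psi(p,t)=\sqrt{p\,\big(s^2p+(1-s^2)t\big)}-sp,\qquad p,t\geq0 .
\]
The square root is the geometric mean of two nonnegative linear functions, so $\psi$ is jointly concave. Also $\psi\geq0$, and a nonnegative concave function on a half-line is nondecreasing. Hence $\psi$ is nondecreasing in $p$. Since
\[
\alpha^2=\theta^2+2\theta(1-\theta)\sqrt t+(1-\theta)^2t
\]
is concave in $t$, so is $f=\psi(\alpha^2,t)$.

Next let $\lambda=\sqrt t$ and $\beta=2/n\in(0,1]$. Then $g=-\lambda G(\lambda)$, where $G=\alpha^{1+\beta}-\alpha/|x|$. As $\alpha$ is affine in $\lambda$ and $\theta^\beta=\rho/|x|$, we have
\[
G''=\beta(1+\beta)(1-\theta)^2\alpha^{\beta-1}\geq0,\qquad-G(0)=\Big(\frac1\rho-1\Big)\theta^{1+\beta}>0 .
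\]
The last inequality uses $\rho<1$. Now $4\lambda^3\partial_t^2=\lambda\partial_\lambda^2-\partial_\lambda$, and convexity gives $\lambda G'-G\geq-G(0)$. Therefore
\[
-4\lambda^3\,\partial_t^2g=\lambda^2G''+\lambda G'-G\geq\lambda^2G''-G(0)>0 .
\]
If $t\leq4$, then $\lambda\leq2$ and $\alpha^{\beta-1}\geq\frac12$, so
\[
-\partial_t^2g\geq\frac\beta{16}(1-\theta)^2+\frac1{32}\Big(\frac1\rho-1\Big)\theta^2 .
\]
The right side has a positive minimum over $\theta\in[0,1]$. This proves (i), and also the strict concavity in (iii).

As $t\to0$, $g$ tends to $0$ uniformly, while $a(\Om)$ and $f$ are nonnegative. Together with concavity this proves (ii). If $v(\Om)=0$, then $\Phi_t\Om=\Om$. Finally, for $t\geq1$ we have $\sqrt t\,(1-\theta)\leq\alpha\leq\sqrt t$. So $f\leq2t$ and $g\leq t/\rho-t^{1+1/n}(1-\theta)^{1+\beta}$, which completes the proof of (iii).
\end{proof}

Differentiating (\ref{E:fg}) at $t=1$, we find
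\begin{equation}\label{E:eprime}
e_\Om'(1)=\int_{\partial^*\Om\setminus\overline B}\dot f\,d\mH^n+n\int_{\Om\setminus B}\dot g\,dx ,
\end{equation}
where
\[
\dot f=(1-\theta)(1-s)+\frac\theta2(1-s^2),\qquad\dot g=\Big(1-\frac\theta2\Big)\Big(\frac1{|x|}-1\Big)-\frac{1-\theta}n .
\]
Let $X$ be the Lipschitz vector field equal to $\frac{1-\theta}nx$ outside $B$ and to $0$ in $B$. When testing a compactly supported current with $X$, we cut $X$ off outside a large ball. We have $n\dot g=\Div\big((1-\theta)(1-|x|)\,x/|x|\big)$, and the field in parentheses vanishes on $\{|x|=\rho\}$. Hence, for bounded $\Om$,
\begin{equation}\label{E:balance}
e_\Om'(1)=\int_{\partial^*\Om\setminus\overline B}\Big((1-\theta)(1-x\cdot\nu)+\frac\theta2(1-s^2)\Big)d\mH^n=\delta\A_{\partial\Om}(X).
\end{equation}
For the second equality, note that the tangential derivative of $X$ vanishes almost everywhere on $\partial^*\Om\cap\overline B$, because $X$ vanishes there.

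\subsection{Sets of small exterior volume}

As in \cite{ZZ19}, the mountain pass comes from the isoperimetric inequality at small volumes. We need it in the following form.

\begin{lemma}\label{L:v0}
There is $v_0=v_0(n,\rho)>0$ such that $e_\Om'(1)>0$ whenever $0<v(\Om)<v_0$.
\end{lemma}

\begin{proof}
We have $\dot g\geq-2$ everywhere, and $\dot g=\frac12(\frac1\rho-1)>0$ at $|x|=\rho$. Choose $\rho_1>\rho$ and $\delta>0$ so that $\dot g\geq\delta$ for $\rho\leq|x|\leq\rho_1$. Let $\eta=1-\theta$, extended by zero to $B$, and put
\[
v=v(\Om),\qquad w=|\Om\setminus B_{\rho_1}|,\qquad I=\int_{\partial^*\Om}\eta\,(1-s)\,d\mH^n .
\]
Suppose that $v>0$ and $e_\Om'(1)\leq0$. By (\ref{E:eprime}), $I+n\delta(v-w)\leq2nw$. Thus $I+v\leq Cw$, and in particular $w>0$. Here and in the rest of the proof $C$ depends only on $n$ and $\rho$. By the divergence theorem,
\[
\int_{\partial^*\Om}\eta\,d\mH^n=I+\int_\Om\Div\Big(\eta\frac x{|x|}\Big)\leq I+Cv .
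\]
The function $\eta$ is Lipschitz, and has a positive lower bound outside $B_{\rho_1}$. So the Sobolev inequality for $\eta\chi_\Om$ gives
\[
w^{\frac n{n+1}}\leq C\Big(\int_{\partial^*\Om}\eta\,d\mH^n+\int_\Om|\nabla\eta|\Big)\leq C(I+v)\leq Cw .
\]
This bounds $w$, and hence $v$, from below.
\end{proof}

Suppose that $v(\Om)>0$. By the group law, $e_{\Phi_t\Om}'(1)=t\,e_\Om'(t)$. Also $0<v(\Phi_t\Om)\leq\sqrt t\,v(\Om)$ for $t\leq1$. So $e_\Om'>0$ near $t=0$, and by Proposition \ref{P:concave}, $e_\Om$ has a unique maximum point $\tau(\Om)\in(0,\infty)$. The maximal slice $\Phi_{\tau(\Om)}\Om$ belongs to
\[
\N=\{\Om\in\C:\ v(\Om)>0,\ e_\Om'(1)=0\}.
\]

\subsection{Sweepouts}

\begin{definition}
A \emph{sweepout} is a continuous path $\{\Om^y\}_{y\in[y_0,y_1]}$ in $\C$ with $v(\Om^{y_0})<v_0$ and $E(\Om^{y_1})<0$. The \emph{min-max value} is
\[
\bL=\inf_{\{\Om^y\}}\ \sup_yE(\Om^y).
\]
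A set $\Om\in\N$ with $E(\Om)=\bL$ is called \emph{optimal}.
\end{definition}

If $v(\Om)>0$, then $\{\Phi_t\Om\}_{t\in[t_0,t_1]}$ is a sweepout for $t_0$ small and $t_1$ large. We call it a \emph{radial sweepout}. We can now state our main result in full.

\begin{theorem}\label{T:main}
We have $0<\bL<\omega$, and an optimal set exists. Every optimal set $\Om$ is bounded, and $T_1=T_0+\partial\Om$ has the following properties.
\begin{itemize}
\item[(i)] $T_1$ is a CMC current with boundary $[[\Ga]]$, and $\A(T_1)=\A(T_0)+\bL$.
\item[(ii)] Neither $T_0$ nor $T_1$ has a nonzero closed part.
\item[(iii)] $\spt T_1\not\subset\overline B_1$, and $T_1$ minimizes $\A$ among all CMC currents with this property.
\end{itemize}
\end{theorem}

\begin{proof}
The first sentence is proved in Propositions \ref{P:tight}, \ref{P:strict} and \ref{P:exist}. The rest consists of Theorem \ref{T:reg} and Proposition \ref{P:large}.
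\end{proof}

\section{Tightening}

Here we show that it suffices to use radial sweepouts. We then compare $\bL$ with the energy of a sphere, and deduce that an optimal set exists.

\subsection{Reduction to radial sweepouts}

\begin{proposition}[Tightening]\label{P:tight}
We have $\bL=\inf_\N E$. In particular $\max e_\La\geq\bL$ whenever $v(\La)>0$. Moreover
\begin{equation}\label{E:vbounds}
v_0\leq v(\Om)\leq E(\Om)/\kappa\qquad\text{for all }\Om\in\N,
\end{equation}
so that $\bL\geq\kappa v_0>0$.
\end{proposition}

\begin{proof}
Let $\Om\in\N$. Proposition \ref{P:concave}(i) gives $e_\Om(t)\leq E(\Om)-\kappa v(\Om)(t-1)^2$ on $(0,4]$. Letting $t\to0$ proves the upper bound in (\ref{E:vbounds}). The lower bound is Lemma \ref{L:v0}.

Radial sweepouts show that $\bL\leq\inf_\N E$. Suppose that some sweepout has $\ell:=\sup_yE(\Om^y)<\inf_\N E$. Write $e_y=e_{\Om^y}$, and define
\begin{align*}
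I_+&=\{y:\ v(\Om^y)<v_0,\text{ or }e_y(t)>\ell\text{ for some }t>1\},\\
I_-&=\{y:\ e_y(t)>\ell\text{ for some }t<1\}.
\end{align*}
Both sets are relatively open, since $y\mapsto e_y(t)$ is lower semicontinuous. They cover $[y_0,y_1]$, because $\max e_y>\ell\geq e_y(1)$ whenever $v(\Om^y)>0$. By concavity and Lemma \ref{L:v0}, we have $e_y'(1)\geq0$ on $I_+$ and $e_y'(1)<0$ on $I_-$. So the two sets are disjoint. Now $y_0\in I_+$, while $y_1\notin I_+$ by Proposition \ref{P:concave}(ii). This contradicts the connectedness of the interval.
\end{proof}

\subsection{Comparison with the sphere}

\begin{lemma}\label{L:inside}
If $\Om$ is optimal, then $T_0+\partial\Om$ minimizes $\A$ in $B$.
\end{lemma}

\begin{proof}
Let $w\in\BV$ have compact support in $B$, and put $u=\chi_\Om+w$. We must show that $E(u)\geq E(\Om)$. The set $\La=\{u\geq1\}$ agrees with $\Om$ outside a compact subset of $B$. So $\La\in\N$ by (\ref{E:eprime}), and $E(\La)\geq\bL$. The sets $\{u\geq k\}$ with $k\geq2$ lie in $B$. Both parts of Lemma \ref{L:levels} then give $E(u)\geq E(\La)\geq\bL=E(\Om)$.
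\end{proof}

\begin{proposition}\label{P:strict}
$\bL<\omega$.
\end{proposition}

\begin{proof}
Since $T_0\neq0$, it has a regular point $p\notin\Ga$. Let $K$ be a unit ball whose boundary passes through $p$ and is transverse to $\spt T_0$ there. We have $v(K)>0$ because $\rho<1$, and $e_K'(1)=0$ by (\ref{E:balance}). Thus $K\in\N$, and
\[
\bL\leq E(K)\leq\M(\partial K)-n|K|=\omega .
\]
If $\bL=\omega$, then $K$ is optimal. By Lemma \ref{L:inside} and Theorem \ref{T:DS}, $T_0+\partial K$ is then regular in $B$. But near $p\in B$ its support consists of two transverse hypersurfaces, so its singular set has dimension at least $n-1$. This is a contradiction.
\end{proof}

\subsection{Existence of an optimal set}

The next argument follows the concentration-compactness method of Lions \cite{Li84}.

\begin{proposition}\label{P:exist}
There exists an optimal set.
\end{proposition}

\begin{proof}
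Take $\Om_j\in\N$ with $E(\Om_j)\to\bL$. The volumes $|\Om_j|$ are bounded by (\ref{E:vbounds}). So are the perimeters, since
\[
\M(\partial\Om_j)\leq E(\Om_j)+2\M(T_0)+n|\Om_j| .
\]
After passing to a subsequence, $\Om_j\to\Om\in\C$ in $L^1_{loc}$, and $|(\Om_j\triangle\Om)\cap B_{j+1}|\to0$. Then $|\Om_j\cap(B_{j+1}\setminus B_j)|\to0$. Hence there are radii $r_j\in(j,j+1)$ such that the two traces of $\chi_{\Om_j}$ on $\{|x|=r_j\}$ agree, and their integrals tend to zero. Put
\[
\Om_j'=\Om_j\cap B_{r_j},\qquad\Om_j''=\Om_j\setminus B_{r_j}.
\]
Then $\Om_j'\to\Om$ in $L^1$. We may assume that $\M(\partial\Om_j'')\to P_\infty$ and $|\Om_j''|\to V_\infty$. By (\ref{E:vbounds}),
\begin{equation}\label{E:nonvanish}
v(\Om)+V_\infty\geq v_0 .
\end{equation}

Fix $t>0$. By the choice of $r_j$,
\[
E(\Om_j)\geq E(\Phi_t\Om_j)=E(\Phi_t\Om_j')+\M(\partial(\Phi_t\Om_j''))-n|\Phi_t\Om_j''|+o(1).
\]
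As $|x|\to\infty$, the differential of $\Phi_t$ tends to $t^{1/n}$ times the identity. By lower semicontinuity we obtain
\begin{equation}\label{E:split}
\bL\geq e_\Om(t)+q(t)\quad\text{for all }t>0,\qquad q(t):=tP_\infty-n\,t^{1+1/n}V_\infty .
\end{equation}
Define $z(t)\geq0$ by $\omega z^{n+1}=t^{1+1/n}V_\infty$. By (\ref{E:iso}),
\[
q(t)\geq\omega\big((n+1)z^n-nz^{n+1}\big).
\]
Let $t_*$ be the time at which $z=1$, with $t_*=\infty$ if $V_\infty=0$. Then $q\geq0$ on $(0,t_*)$, and $q(t_*)\geq\omega$ if $t_*$ is finite. Let $\tau=\tau(\Om)$, with $\tau=\infty$ if $v(\Om)=0$. By Proposition \ref{P:concave}(ii), $e_\Om(t)\geq0$ for all finite $t\leq\tau$.

By (\ref{E:nonvanish}), at least one of $t_*,\tau$ is finite. If $t_*\leq\tau$, then (\ref{E:split}) at $t_*$ gives $\bL\geq\omega$, contrary to Proposition \ref{P:strict}. Therefore $\tau<t_*$, and (\ref{E:split}) at $\tau$ gives $E(\Phi_\tau\Om)\leq\bL$. Since $\Phi_\tau\Om\in\N$, this set is optimal.
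\end{proof}

\section{Almost minimizing}

Throughout this section $\Om$ is an optimal set. Lemma \ref{L:inside} controls it in $B$, and we now study it away from $\spt T_0$.

\subsection{First variation}

Let $Y$ be a smooth vector field with compact support in $\R^{n+1}\setminus\spt T_0$, and let $\Psi_\ep$ be its flow. Define
\begin{equation}\label{E:F}
F(t,\ep)=E(\Psi_\ep\Phi_t\Om).
\end{equation}
The difference $F(t,\ep)-e_\Om(t)$ is the change in perimeter minus $n$ times the change in volume. By the area formula it is a sum of integrals over bounded subsets of $\partial^*\Om$ and $\Om$. Treating $\overline B$ and its complement separately, we see that the integrands are smooth in $(t,\ep)$, with locally uniformly bounded derivatives. So $F$ is smooth.

\begin{lemma}\label{L:stationary}
There are numbers $t_\ep$, tending to $1$ as $\ep\to0$, such that $F(t_\ep,\ep)\geq\bL=F(1,0)$. Consequently $\partial\Om$ is stationary in $\R^{n+1}\setminus\spt T_0$, and $\Om$ is bounded.
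\end{lemma}

\begin{proof}
Choose $t_0<1<t_1$ so that $\{\Phi_t\Om\}_{t\in[t_0,t_1]}$ is a sweepout. For small $|\ep|$, its image under $\Psi_\ep$ is again a sweepout. Hence a maximum point $t_\ep$ of $F(\cdot,\ep)$ on $[t_0,t_1]$ satisfies $F(t_\ep,\ep)\geq\bL$. Since $1$ is the only maximum point of $F(\cdot,0)$, we have $t_\ep\to1$.

Suppose that $\partial_\ep F(1,0)=\delta\A_{\partial\Om}(Y)$ is nonzero. For small $\ep$ of the opposite sign we would get $F(t_\ep,\ep)<F(t_\ep,0)\leq\bL$, which is impossible. This proves stationarity.

By the monotonicity formula, $P(\Om;B_1(p))$ has a uniform positive lower bound over $p\in\partial^*\Om$ with $|p|>2$. As the perimeter is finite, $\partial^*\Om$ is bounded. As the volume is finite, $\Om$ is bounded too, up to a null set.
\end{proof}

\subsection{Comparison in small balls}

\begin{proposition}\label{P:am}
There are $C,r_0>0$ such that
\[
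P(\Om;B_r(p))\leq P(\La;B_r(p))+Cr^{n+1}
\]
whenever $B_r(p)\cap\overline B_R=\emptyset$, $r\leq r_0$, and $\La\in\C$ satisfies $\La\triangle\Om\subset\subset B_r(p)$.
\end{proposition}

\begin{proof}
Put $\mu=P(\Om;B_r(p))$. The perimeter measure is finite and has no atoms, so $\mu\to0$ as $r\to0$, uniformly in $p$. We first show that, for $r_0$ small,
\begin{equation}\label{E:am}
\mu\leq P(\La;B_r(p))+Cr^{n+1}+C\mu^2 .
\end{equation}
We may assume that $P(\La;B_r(p))\leq\mu$. The integrands in (\ref{E:eprime}) are bounded and $e_\Om'(1)=0$. So $d:=e_\La'(1)$ satisfies
\[
|d|\leq C(\mu+r^{n+1}).
\]
Let $\kappa_1=\kappa v_0/2$. For $r_0$ small we have $v(\La)\geq v_0/2$ and $|d|\leq\kappa_1$. By Proposition \ref{P:concave}(i),
\[
e_\La(t)\leq E(\La)+d\,(t-1)-\kappa_1(t-1)^2\qquad\text{for }0<t\leq4 .
\]
In particular $e_\La(2)\leq e_\La(1)$, so the maximum of $e_\La$ is attained in $(0,2]$. Proposition \ref{P:tight} now gives
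\[
E(\Om)=\bL\leq\max e_\La\leq E(\La)+\frac{d^2}{4\kappa_1}.
\]
On the other hand, $T_0$ vanishes in $B_r(p)$, so
\[
E(\Om)-E(\La)\geq\mu-P(\La;B_r(p))-n\omega r^{n+1}.
\]
This proves (\ref{E:am}).

Apply (\ref{E:am}) to $\La=\Om\setminus B_{r'}(p)$ and let $r'\uparrow r$. We obtain $\mu\leq Cr^n+C\mu^2$. After decreasing $r_0$ we have $C\mu\leq\frac12$, and thus $\mu\leq2Cr^n$. Since $2n\geq n+1$, the last term of (\ref{E:am}) is therefore $O(r^{n+1})$.
\end{proof}

\section{Regularity for the min-max hypersurface}

We now show that an optimal set gives a CMC current which is large and has no closed components. Theorem \ref{T:A} will then follow. Let $\Om$ be optimal, and let $T_1=T_0+\partial\Om$.

\begin{theorem}[Regularity]\label{T:reg}
The set $\Om$ is bounded, $T_1$ is a CMC current, and $\A(T_1)=\A(T_0)+\bL$.
\end{theorem}

\begin{proof}
By Lemma \ref{L:stationary}, $\Om$ is bounded. So $T_1$ has compact support, and $\A(T_1)-\A(T_0)=E(\Om)=\bL$. By Lemma \ref{L:inside} and Theorem \ref{T:DS}, $T_1$ is regular in $B$ and stationary in $B\setminus\Ga$.

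In $U=\R^{n+1}\setminus\overline B_R$ we have $T_1=\partial\Om$, and this is stationary by Lemma \ref{L:stationary}. By Proposition \ref{P:am} and Theorem \ref{T:Tam}, it is a $C^{1,\gamma}$ hypersurface outside a set of the allowed size. A stationary $C^{1,\gamma}$ hypersurface is smooth by elliptic regularity. The open sets $B$ and $U$ cover $\R^{n+1}$, so the proof is complete.
\end{proof}

\subsection{Closed components}

The union of a small solution and a disjoint unit sphere is also a CMC current. To exclude this possibility, we bound the energy of all solutions from below.

\begin{lemma}\label{L:least}
Let $T$ be a CMC current, and let $T'$ be a part of $T$ in $\R^{n+1}$ with $\partial T'=[[\Ga]]$. Then $\A(T')\geq\A(T_0)$. If $\spt T'\not\subset\overline B$, then $\A(T')\geq\A(T_0)+\bL$.
\end{lemma}

\begin{proof}
Write $T'=T_0+\partial u$, and put $\La_k=\{u\geq k\}$ for $k\geq1$. In $U=\R^{n+1}\setminus\overline B_R$ we have $T'=\partial u$, so each $\partial\La_k$ is a part of $T$ in $U$. The field $X$ is supported in $U$. By Lemma \ref{L:parts}(i) and (\ref{E:balance}), $e_{\La_k}'(1)=0$. Hence $E(\La_k)\geq0$ by Proposition \ref{P:concave}(ii), and Lemma \ref{L:levels} gives
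\[
\A(T')-\A(T_0)=E(u)\geq E(\La_1)\geq0 .
\]
If $v(\La_1)>0$, then $\La_1\in\N$ and $E(\La_1)\geq\bL$. Otherwise $u\leq0$ almost everywhere outside $B$. Since $\Div X\geq0$, Lemma \ref{L:parts}(i) for $T'$ in $U$ then gives
\[
\int\Div_{T'}X\,d\|T'\|=n\int X\cdot\nu\,d\|T'\|=n\int u\Div X\leq0 .
\]
But $\Div_{T'}X\geq1-\theta>0$ outside $\overline B$, and it vanishes almost everywhere on $\overline B$. So in this case $\spt T'\subset\overline B$.
\end{proof}

\begin{proposition}\label{P:large}
Neither $T_0$ nor $T_1$ has a nonzero closed part. Moreover $\spt T_1\not\subset\overline B_1$, and $T_1$ minimizes $\A$ among CMC currents with this property.
\end{proposition}

\begin{proof}
Suppose that $Z$ is a nonzero closed part of $T_i$, where $i=0$ or $1$. By Lemmas \ref{L:least} and \ref{L:parts}(ii),
\[
\A(T_0)+\bL\geq\A(T_i)=\A(T_i-Z)+\A(Z)\geq\A(T_0)+\omega .
\]
This contradicts Proposition \ref{P:strict}.

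Suppose next that $\spt T_1\subset\overline B_1$. Both terms of the integrand in (\ref{E:balance}) are then nonnegative, and the integral is zero. Hence $x\cdot\nu=1$, and so $|x|=1$, almost everywhere on $\partial^*\Om\setminus\overline B$. Since $\Om$ is bounded and $v(\Om)>0$, it follows that $\Om\setminus B=B_1\setminus B$ up to a null set. The unit sphere is then a closed part of $T_1$, which we have just excluded. The last assertion follows from Lemma \ref{L:least} with $T'=T$.
\end{proof}

\subsection{Connected boundaries}

\begin{proof}[Proof of Theorem \ref{T:A}]
Let $\Ga$ be connected, and put $\Si_i=\spt T_i$ for $i=0,1$. We already know that $\Si_0\subset\overline B_R$ and $\Si_1\not\subset\overline B_1$. Three things remain to be checked.

\medskip
\noindent\textbf{Step 1:} \emph{$\Si_i$ is a connected hypersurface with boundary $\Ga$, and $T_i$ has multiplicity one.}

Let $\mS_i$ be the singular set of $T_i$. The integer $m$ in Definition \ref{D:regular}(b) is locally constant on $\Ga$, hence constant. If $m\geq2$, then $\Si_i\setminus\mS_i$ is an oriented hypersurface without boundary. Taken with multiplicity one, it is a closed part of $T_i$ by Lemma \ref{L:parts}(i), which contradicts Proposition \ref{P:large}. So $m=1$, and $\Si_i\setminus\mS_i$ is a smooth embedded hypersurface with boundary $\Ga$.

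A component of $\Si_i\setminus\mS_i$ that does not contain $\Ga$ would again give a closed part. Thus $\Si_i\setminus\mS_i$ is connected, and so is its closure $\Si_i$. The multiplicity is locally constant and equals one near $\Ga$, so it equals one everywhere.

\medskip
\noindent\textbf{Step 2:} \emph{If $n\leq6$, then $\Si_0\cap\Si_1=\Ga$.}

Let $p\in(\Si_0\cap\Si_1)\setminus\Ga$. In a small ball about $p$ we have $T_i=\partial U_i$, where $U_i$ is one side of $\Si_i$. By the Constancy Theorem, $\chi_{U_1}-\chi_{U_0}-\chi_\Om$ is constant in this ball. So $\chi_{U_1}-\chi_{U_0}$ cannot take both values $1$ and $-1$ on sets of positive measure, and one of $U_0,U_1$ contains the other. The two hypersurfaces therefore touch at $p$ from one side, with the same normal and the same mean curvature. By the strong maximum principle they coincide near $p$.

Thus $(\Si_0\cap\Si_1)\setminus\Ga$ is open and closed in the connected manifold $\Si_1\setminus\Ga$. It is not the whole manifold, since $\Si_1$ leaves $\overline B_1$. So it is empty.

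\medskip
\noindent\textbf{Step 3:} \emph{If $n\leq6$, then $\Si_1$ has Morse index one.}

On $\Si_1$ we have $\Delta|x|^2=2n-2n\,x\cdot\nu\geq2n(1-|x|)$ and $|A|^2\geq n$. The function $\varphi=(|x|^2-1)_+$ is nonzero and vanishes near $\Ga$. It satisfies
\[
Q(\varphi)=-\int_{\Si_1}\varphi\big(\Delta|x|^2+|A|^2\varphi\big)\leq-n\int_{\Si_1}\varphi\,(|x|-1)^2<0 .
\]
So the index is at least one.

Suppose that $Q$ is negative definite on a two-dimensional subspace $W$ of $C_c^\infty(\Si_1\setminus\Ga)$. By Step 2 we can extend the fields $\varphi\nu$, linearly in $\varphi\in W$, to fields $Y_\varphi$ with compact support in $\R^{n+1}\setminus\Si_0$. Let $F_\varphi$ be the corresponding function (\ref{E:F}). The number $\partial_t\partial_\ep F_\varphi(1,0)$ is linear in $\varphi$, so it vanishes for some $\varphi\neq0$. For this $\varphi$, the point $(1,0)$ is critical for $F_\varphi$, and the Hessian there is diagonal with entries $e_\Om''(1)<0$ and $Q(\varphi)<0$. Hence $(1,0)$ is a strict local maximum of $F_\varphi$. This contradicts Lemma \ref{L:stationary}, so the index is exactly one.

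\medskip
Undoing the normalization $c=n$ completes the proof.
\end{proof}

\end{document}
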